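\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\UN}{\mathrm U(N)}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\nz}{\mathsf N}
\newcommand{\sh}{\mathsf t}
\newcommand{\kk}{\mathsf k}
\newcommand{\vv}{\mathsf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}

\title{Deconfinement and string tension in four-dimensional lattice Yang-Mills at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

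\begin{document}
\maketitle

\begin{abstract}
We consider Wilson's lattice Yang-Mills theory in four dimensions, with any compact gauge group $G\subseteq\UN$ and large inverse coupling $\beta$. Asymptotic freedom predicts that confinement cannot be seen below a length which is exponentially large in $\beta$. We prove two forms of this prediction, with a non-optimal constant in the exponent. First, if the thermal direction has length $\tau=2^n$, then center symmetry is spontaneously broken as soon as $\beta\ge C\log\tau$. The 1983 theorem of Borgs and Seiler requires $\beta\ge C\tau$. Second, at zero temperature the string tension of the static quark potential is at most $e^{-c\beta}$, in place of the classical bound $O(1/\beta)$.

The main tool is a Gaussian domination inequality for arbitrary Lipschitz observables. We obtain it by applying an expansion, which resembles the plaquette-count expansion and strand-by-strand exploration of Cao, Park and Sheffield, to the plaquettes that cross a single hyperplane. We combine it with a multiscale estimate for block fields in which the first-order errors cancel.
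\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Heuristically, four-dimensional non-abelian Yang-Mills theory has a single length scale, which is generated by the coupling constant. For $G=\mathrm{SU}(N)$, in the normalization below, asymptotic freedom predicts that this scale is $\exp((24\pi^2/11+o(1))\beta)$ lattice spacings. Above it quarks should be confined, and below it the gauge field should be nearly flat. The first statement is a famous open problem (see \cite{Cha19}), and we do not address it. This paper is about the second.

Fix a compact group $G\subseteq\UN$. Let $\Lambda_\tau=(\Z/\tau\Z)\times\Z^3$, with coordinates $x_0,x_1,x_2,x_3$, and let $\Lambda_\infty=\Z^4$. The physical temperature is $1/\tau$. A configuration $Q$ assigns a matrix $Q_e\in G$ to each directed edge, with $Q_{e^{-1}}=Q_e^*$, and $Q_\gamma$ denotes the product along a path $\gamma$. We study the Gibbs states of Wilson's model \cite{Wil74}, whose formal density is
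\begin{equation}\label{eq:wilson}
\prod_p\exp\big(2N\beta\re\Tr Q_p\big)\prod_e dQ_e .
\end{equation}
Here $p$ runs over unoriented plaquettes and $dQ_e$ is Haar measure. The Wilson loop observable of a loop $\ell$ is $W_\ell=N^{-1}\re\Tr Q_\ell$.

There are two standard ways to measure the confinement scale.
\begin{enumerate}
\item \textbf{The deconfinement temperature.} Let $Z_G=\{\zeta\in\mathbb C:\zeta I\in G\}$. When $\tau<\infty$, multiplying every edge from $\{x_0=0\}$ to $\{x_0=1\}$ by $\zeta\in Z_G$ preserves \eqref{eq:wilson}. This is \emph{center symmetry}, and deconfinement at positive temperature means that it is spontaneously broken. The predicted threshold is $\beta\asymp\log\tau$. Borgs and Seiler \cite{BS83} proved symmetry breaking for $\beta\ge C\tau$. See also Tomboulis and Yaffe \cite{TY85} for $\mathrm{SU}(2)$.
\item \textbf{The string tension.} When $\tau=\infty$, the energy of a static quark and antiquark at distance $R$ should grow like $\sigma R$, with $\sigma$ exponentially small in $\beta$. Seiler's reflection argument \cite{Sei78} bounds $\sigma$ by $-\log\langle W_p\rangle=O(1/\beta)$.
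\end{enumerate}
Thus in both cases the classical bounds are powers of $\beta$, while the predictions are exponential. To our knowledge, no bound of the predicted form was known for $\mathrm{SU}(N)$, for any $N\ge2$. (The group $\mathrm U(1)$ behaves differently, and is deconfined at large $\beta$ even at zero temperature \cite{Gut80,FS82}.)

\subsection{Surface sums and strands}

Cao, Park and Sheffield \cite{CPS23} expand \eqref{eq:wilson} according to the number $K(p)$ of copies of each plaquette. They cut loops into strands and follow one strand at a time. The strand is either attached to a copy of a plaquette, or it is joined to another strand. This bookkeeping underlies their surface sums and their single-location master loop equation.

Our expansion resembles this bookkeeping, but involves only the plaquettes which cross one hyperplane. The counts $K$ then index an orthogonal basis of a Hilbert space, so that a sum over strand diagrams can be read as a squared norm. For a suitable vector, the diagrams without turnarounds give minus the squared increment of an observable across the hyperplane. The remaining diagrams give its variance under a small random perturbation of the links. Positivity of the norm says that the variance dominates the increment. We do not integrate out the links, so no Weingarten weights appear.

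\subsection{Main results}

We state the results informally here. The precise versions are Theorems \ref{thm:deconf} and \ref{thm:tension} and Proposition \ref{prop:gd}.

\begin{theorem}[Deconfinement at logarithmic coupling]\label{thm:inf1}
If $\tau\ge8$ is a power of two and $\beta\ge C\log\tau$, then center symmetry is spontaneously broken on $\Lambda_\tau$.
\end{theorem}

\begin{theorem}[Exponentially small string tension]\label{thm:inf2}
For large $\beta$, the string tension of the static potential is at most $e^{-c\beta}$ in every infinite-volume limit with periodic boundary conditions. Moreover, an area law for rectangular Wilson loops which holds uniformly over Gibbs states must have area coefficient at most $e^{-c\beta}$.
\end{theorem}

\begin{theorem}[Nonlinear Gaussian domination]\label{thm:inf3}
Let $f$ be a gauge-invariant $L$-Lipschitz function of the links in a hyperplane, averaged over Gaussian noise of variance $1/(2N\beta)$. The change in $f$ when the hyperplane is moved by $t$ steps is sub-Gaussian, with variance $O(tL^2/\beta)$.
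\end{theorem}

In a three-dimensional hyperplane, an average of the gauge field at scale $t$ has $L^2\asymp1/t$. So Theorem \ref{thm:inf3} charges $O(1/\beta)$ for each dyadic scale, and we can afford $c\beta$ scales.

\begin{remark}
The constants depend only on $N$, but we do not obtain the predicted value $24\pi^2/11$. The order parameter in Theorem \ref{thm:inf1} is a smeared Polyakov loop. The statement about rectangles in Theorem \ref{thm:inf2} concerns a supremum over periodic Gibbs states. It bounds Wilson's string tension in the usual sense whenever that state is unique, as is expected for $\mathrm{SU}(N)$ at large $\beta$. Area laws that hold for all Gibbs states are those considered in \cite{Cha21}.
\end{remark}

\subsubsection{Discussion of Borgs--Seiler and Ba\l aban}

Borgs and Seiler extend the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76} to one particular polynomial in the links, the straight Polyakov loop. Its sensitivity to noise grows with its length, which is why they need $\tau\lesssim\beta$. Theorem \ref{thm:inf3} allows us to use a much less sensitive observable. From \cite{BS83} we also borrow the observation that reflection positivity in the thermal direction bounds the second moment of a Polyakov loop from below.

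Ba\l aban's renormalization group (see \cite{Bal85,Bal89}) also reaches exponentially large scales, and proves ultraviolet stability in finite volume. Our block fields are a variant of his averages. However, we never compute an effective action, and our estimates hold directly in infinite volume.

Several other ingredients have classical sources. The Schwarz inequality of Section \ref{sec:fold} is modeled on \cite{FILS78}, the multiple reflection bound on \cite{GJ87}, and the tilted transfer operators on \cite{Dav87}. The gauge constructed in Section \ref{sec:lip} is a discrete analog of Tao's caloric gauge \cite{Tao04}. The direct sum trick used there is standard in the theory of operator Lipschitz functions.

\subsection{Summary of paper and reading guide}

Section \ref{sec:not} fixes notation. Section \ref{sec:cut} contains the probabilistic tools, and shows that Lipschitz observables are nearly unchanged by translations. Section \ref{sec:block} is deterministic and can be read independently of Section \ref{sec:cut}. It shows that block fields are Lipschitz as long as the squared curvatures at smaller scales have a small sum. In Section \ref{sec:small} we use that curvature is odd under a reflection to show that a nearly translation-invariant curvature is small. This closes an induction over scales. Section \ref{sec:main} deduces the main theorems, and Section \ref{sec:open} lists some questions.

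\section{Notation and background}\label{sec:not}

\begin{itemize}
\item We write $\beta'=2N\beta$. The constants $C,c>0$ never depend on $\beta$, $\tau$ or the scale. Three parameters $m$ (large), $\eps$ (small) and $\delta$ (small) are chosen in this order, depending only on $N$. A constant which multiplies $\eps$ or $\delta$ does not depend on that parameter.
\item For matrices, $\langle A,B\rangle=\re\Tr AB^*$ and $|A|^2=\langle A,A\rangle$. Lipschitz constants refer to the norm $\|Q\|^2=\sum_e|Q_e|^2$, with each edge counted once. Lattice distances are in the sup norm.
\item Lattice symmetries act on functions by moving their supports, and $\sh_z$ is translation by $z$. A function is \emph{local} if it depends on finitely many edges. The \emph{slice} is $\Sigma=\{x_3=0\}$.
\item We let $d\in\{3,4\}$ be the number of infinite directions of $\Lambda_\tau$, and $\Z^d$ the corresponding group of translations.
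\end{itemize}

\subsection{Gibbs states and reflections}

Let $\mc G$ be the set of Gibbs states which are invariant under a finite-index subgroup of $\Z^d$. Define
\[
\omega(F)=\sup_{\mu\in\mc G}\mu(F).
\]
This functional is invariant under lattice symmetries. We will use that changing the boundary condition of a box of side $O(n)$ changes densities and partition functions by a factor $e^{O(n^{d-1})}$. The implied constant in this notation may depend on everything except $n$.

A \emph{mirror} is the reflection $\theta$ in a hyperplane $\{x_i=s\}$ or $\{x_i\pm x_j=s\}$, where $i\ne j$ belong to $\{1,2,3\}$ and $s\in\Z$. Having chosen one of the two closed half-spaces, we call a local function \emph{one-sided} if it is supported there. A state $\nu$ is \emph{$\theta$-positive} if it is $\theta$-invariant and $\nu(F\,\theta F)\ge0$ for all bounded real one-sided $F$. Let $\mc G_\theta$ be the set of $\theta$-positive states in $\mc G$.

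A \emph{torus state} is a weak limit of the measures \eqref{eq:wilson} with periodic boundary conditions of even period. It is a translation-invariant Gibbs state. By the Markov property on the torus, it is positive for reflections in coordinate hyperplanes. For even $\tau$ this includes $x_0\mapsto-x_0$, with half-space $\{0\le x_0\le\tau/2\}$.

\subsection{Noise and Lipschitz extensions}

Let $\xi_e$ be independent centered Gaussian $N\times N$ complex matrices, with variance $1/\beta'$ in each real coordinate and $\xi_{e^{-1}}=\xi_e^*$. Put
\[
Y=Q+\xi,\qquad (\nz\Phi)(Q)=\E_\xi\,\Phi(Q+\xi).
\]
Expectations of functions of $Y$ always include the noise. If $\nu$ is $\theta$-positive and $F$ is a bounded one-sided function of $Y$ with values in a Euclidean space, then
\begin{equation}\label{eq:noisyrp}
\nu\langle F,\theta F\rangle\ge\nu\langle\nz F,\theta\nz F\rangle\ge0 .
\end{equation}
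To see this, condition on the noise in the hyperplane and use the convexity of a positive quadratic form.

An $L$-Lipschitz real function $\Phi$ on a set $S$ of configurations has the $L$-Lipschitz extension
\[
\hat\Phi(Y)=\inf_{Y'\in S}\big(\Phi(Y')+L\|Y-Y'\|\big).
\]
It is invariant under every isometry which preserves $S$ and $\Phi$. We also need to extend functions which take values in a disc, or in the set of contractions, and are equivariant under a compact group of linear isometries. For these we extend each coordinate, project onto the target, and average over the group. This gives an equivariant $CL$-Lipschitz extension.

\section{Cutting the surface sum along a hyperplane}\label{sec:cut}

\subsection{Strand-by-strand exploration}

Suppose that all edges in direction $e_3$ carry the identity. Let $x,y\in\R^D$ list the real coordinates of the links in two consecutive slices, multiplied by $\sqrt{\beta'}$. The plaquettes between the slices have weight
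\begin{equation}\label{eq:count}
e^{\langle x,y\rangle}=\sum_{K\in\mathbb N^D}\frac{x^Ky^K}{K!}.
\end{equation}
Here $K$ is a plaquette count in which each copy also carries a matrix index. Up to a constant, this weight is $\kk(x,y)=e^{-|x-y|^2/2}$. In these units the noise $\xi$ is a standard Gaussian vector.

\begin{lemma}[Turnarounds dominate increments]\label{lem:strand}
Let $\Phi:\R^D\to\R$ be bounded and measurable, and put $f=\nz\Phi$. The following kernel is positive semidefinite:
\[
\kk(x,y)\Big[\operatorname{Cov}\big(\Phi(x+\xi),\Phi(y+\xi)\big)-\big(f(x)-f(y)\big)^2\Big].
\]
\end{lemma}

\begin{proof}
It suffices to consider finitely many points. Polynomials are dense in $L^2$ of a finite Gaussian mixture, so we may instead assume that $\Phi$, and hence $f$, is a polynomial.

Consider the inner product $(A,B)=\sum_K\partial^KA(0)\,\partial^KB(0)/K!$ and the functions $E_x(z)=e^{\langle x,z\rangle}$. Then $(E_x,B)=B(x)$, and $(E_x,E_y)$ is the sum \eqref{eq:count}. The shift $K\mapsto K-\delta_i$ gives the single-strand recursion
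\[
(z_iA,B)=(A,\partial_iB).
\]
Let $p,q$ be polynomials, and think of each variable in a monomial as a strand. In $(pE_x,qE_y)$, apply the recursion to the strands of $p$ one at a time. The derivative either falls on $E_y$, in which case the strand crosses a plaquette and is evaluated at $y$, or it falls on $q$, in which case the strand turns around onto a strand of $q$. Summing over the multi-index $\alpha$ of turnarounds gives
\[
(pE_x,qE_y)=e^{\langle x,y\rangle}\sum_\alpha\frac{\partial^\alpha p(y)\,\partial^\alpha q(x)}{\alpha!}.
\]
Take $p=f-f(x)$ and $q=f-f(y)$. The term $\alpha=0$ is $-(f(x)-f(y))^2$. The other terms add up to the covariance, because the Hermite coefficients of $\xi\mapsto\Phi(x+\xi)$ are $\partial^\alpha f(x)/\alpha!$. Thus our kernel is the Gram matrix of the vectors $e^{-|x|^2/2}(f-f(x))E_x$.
\end{proof}

For a finite positive measure $\psi$, write $\|\psi\|_\kk^2=\iint\kk\,d\psi\,d\psi$.

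\begin{lemma}\label{lem:tilt}
There is an absolute constant $C_0$ such that, if $\Phi$ is $L$-Lipschitz and $f=\nz\Phi$, then for all finite positive measures $\psi,\psi'$,
\[
\iint \kk(x,y)e^{f(x)-f(y)}\,d\psi(x)\,d\psi'(y)\le C_0e^{5L^2}\|\psi\|_\kk\|\psi'\|_\kk .
\]
\end{lemma}

\begin{proof}
We normalize $\Phi$ to be $1$-Lipschitz and put the factor $L$ in the exponent. First suppose that $\psi,\psi'$ have norm one and are supported on $\{f\le a\}$ and $\{f\ge a+s\}$. We claim that
\begin{equation}\label{eq:sets}
\iint\kk\,d\psi\,d\psi'\le8\eta,\qquad\eta=e^{-s^2/8}.
\end{equation}
By Cauchy--Schwarz we may assume $\eta\le1/4$. Let $\Phi_0=1\{\Phi>a+s/2\}$. By Gaussian concentration, $\nz\Phi_0\le\eta$ on the first set and $\nz\Phi_0\ge1-\eta$ on the second. On the union of the sets, the covariance in Lemma \ref{lem:strand} for $\Phi_0$ is therefore at most $\eta$. Testing that lemma against $\psi+\psi'$ gives $2(1-2\eta)^2\iint\kk\,d\psi\,d\psi'\le\eta\|\psi+\psi'\|_\kk^2\le4\eta$. This proves \eqref{eq:sets}.

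In general, let $\psi_i,\psi_i'$ be the restrictions to $\{i\le f<i+1\}$. Since $\kk\ge0$, we have $\sum_i\|\psi_i\|_\kk^2\le\|\psi\|_\kk^2$, and likewise for $\psi'$. With $s=(|i-j|-1)_+$, the pair $(i,j)$ contributes at most
\[
8e^{L(s+2)-s^2/8}\|\psi_i\|_\kk\|\psi_j'\|_\kk\le8e^{5L^2+1-s^2/16}\|\psi_i\|_\kk\|\psi_j'\|_\kk .
\]
Now sum over $i,j$ using Young's inequality.
\end{proof}

\subsection{Gaussian domination}

Call a matrix-valued function $f$ of the edges of $\Sigma$ \emph{covariant} if it transforms under gauge transformations like the holonomy of a path, say from $x$ to $y$. For such a function define
\[
f^{(t)}=Q_{[x,x+te_3]}\,(\sh_{te_3}f)\,Q_{[y,y+te_3]}^*,
\]
where the brackets denote straight paths.

\begin{prop}[Nonlinear Gaussian domination]\label{prop:gd}\leavevmode
\begin{enumerate}
\item For $s\in\Z$, let $\Phi_s$ be a real, gauge-invariant, $L_s$-Lipschitz local function on $\Sigma$, with only finitely many nonzero. Put $f_s=\nz\Phi_s$. Then
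\[
\omega\Big(\exp\sum_s(\sh_{se_3}f_s-\sh_{(s+1)e_3}f_s)\Big)\le\exp\Big(\frac5{\beta'}\sum_sL_s^2\Big).
\]
\item Let $\Phi$ be a covariant $L$-Lipschitz local function on $\Sigma$, and put $f=\nz\Phi$. Then for $t\ge1$,
\[
\omega\Big(\exp\frac{\beta'|f-f^{(t)}|^2}{40tL^2}\Big)\le2^{N^2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In either case write the claim as $\omega(\mc F)\le\kappa$, and note that $\mc F$ is gauge-invariant. Fix $\mu\in\mc G$. Choose $M$ larger than the diameter of the region involved, such that $\mu$ is $M\Z^d$-invariant. We will show that, uniformly over $S\subseteq M\{1,\dots,n\}^d$,
\begin{equation}\label{eq:array}
\mu\Big(\prod_{z\in S}\sh_z\mc F\Big)\le e^{O(n^{d-1})}\kappa^{|S|}.
\end{equation}
Given this, multiply by $\eta^{|S|}$, sum over $S$, apply Jensen's inequality and let $n\to\infty$. The result is $\mu(\log(1+\eta\mc F))\le\log(1+\eta\kappa)$. Letting $\eta\downarrow0$ gives $\mu(\mc F)\le\kappa$.

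To prove \eqref{eq:array}, we may replace $\mu$ by the measure with free boundary conditions on a box of side $O(n)$. We may then set the edges in direction $e_3$ equal to $I$. The density becomes a product of weights $\vv$, one for each slice, and of kernels $\kk$, one for each of the $h=O(n)$ pairs of consecutive slices.

In case 1, the observable replaces the $s$-th kernel by a tilted kernel $\kk_s$ as in Lemma \ref{lem:tilt}. Let $c_s$ be the constant given by that lemma. Squared Lipschitz constants add over disjoint supports, so $\prod_sc_s\le C_0^h\kappa^{|S|}$. Let $\rho$ be the top eigenvalue of $\vv^{1/2}\kk\vv^{1/2}$, so that $\|\vv\kk\psi\|_\kk\le\rho\|\psi\|_\kk$. If $\psi\ge0$ and $\varphi=\vv\kk_s\psi$, then
\[
\|\varphi\|_\kk^2=\int(\vv\kk\varphi)\,\kk_s\psi\le c_s\rho\|\varphi\|_\kk\|\psi\|_\kk .
\]
Iterating, the tilted partition function is at most $e^{O(n^{d-1})}\kappa^{|S|}\rho^h$. The untilted one is at least $e^{-O(n^{d-1})}\Tr(\vv^{1/2}\kk\vv^{1/2})^h\ge e^{-O(n^{d-1})}\rho^h$. This proves \eqref{eq:array}.

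In case 2, in this gauge we have $\mc F=\E_g\exp(a\langle g,f-\sh_{te_3}f\rangle)$, where $g$ is a standard Gaussian matrix and $a^2=\beta'/(20tL^2)$. Use an independent $g$ for each $z\in S$, and apply the preceding bound for fixed values of these matrices. This gives \eqref{eq:array} with $\kappa=\E e^{|g|^2/4}=2^{N^2}$.
\end{proof}

Every plaquette contains one of the directions $1,2,3$. So part 2, with $\Phi=Y_e$ and $t=1$, gives
\begin{equation}\label{eq:plaq}
\omega\big(e^{c\beta|Q_p-I|^2}\big)\le C\qquad\text{for all plaquettes }p.
\end{equation}

\subsection{Folding}\label{sec:fold}

We need both coordinate and diagonal mirrors, but we do not know of a periodic state that is positive for both. The next lemma gets around this by allowing the state to change.

\begin{lemma}[Folding]\label{lem:fold}
Let $\theta$ be a mirror, and let $F,F'$ be continuous one-sided functions with values in the same Euclidean space. Then
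\[
\omega\big(\langle F,\theta F'\rangle\big)\le\Big(\sup_{\nu\in\mc G_\theta}\nu\langle F,\theta F\rangle\Big)^{1/2}\Big(\sup_{\nu\in\mc G_\theta}\nu\langle F',\theta F'\rangle\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
After a translation, $\theta x=x-u(x)v$, where $(u,v)$ is $(x_i,2e_i)$ or $(x_i\pm x_j,e_i\pm e_j)$. Fix $\mu\in\mc G$. Choose a large $M$ such that $\mu$ is $M\Z^d$-invariant and $F,F'$ are supported in, say, $\{0\le u\le M\}$. Let $\mathbb L$ be the lattice generated by $Mv$ and $M\Z^d\cap\{u=0\}$. For large odd $n$, put $h=n^{-1/2}$ and consider the model on the torus $\Lambda_\tau/n\mathbb L$ with the extra weight
\[
\exp\Big(h\sum_{z\in\mathbb L/n\mathbb L}\sh_z\langle F,\theta F'\rangle\Big).
\]
Let $Z_{F,F'}$ be its partition function, and let $Z$ be the partition function without this weight.

The hyperplanes $u\in M\Z$ cut the torus into $2n$ slabs, and consecutive slabs are mirror images. A plaquette which lies in no slab is bisected by a diagonal hyperplane. Its weight is $\exp(\beta'\langle X,X'\rangle)$, where $X,X'$ are the holonomies of its two halves. Expand these weights and the extra weight as in \eqref{eq:count}, giving a factor $K!^{-1/2}$ to each side. Split the weight of each plaquette within a hyperplane equally between the two sides. Integrating over the interior of a slab now gives a real kernel $A_F$ or $A_{F'}$, whose arguments are the links and the counts on the two boundary hyperplanes. This kernel is Hilbert--Schmidt by \eqref{eq:count}, and $Z_{F,F'}=\Tr(A_FA_{F'}^*)^n$. H\"older's inequality for Schatten norms gives
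\[
Z_{F,F'}^2\le Z_{F,F}Z_{F',F'}.
\]

By comparison with $\mu$ and Jensen's inequality,
\[
\log(Z_{F,F'}/Z)\ge hn^d\mu\langle F,\theta F'\rangle-O(n^{d-1}).
\]
By convexity in $h$, we have $\log(Z_{F,F}/Z)\le hn^d\nu_n\langle F,\theta F\rangle$, where $\nu_n$ is the measure with partition function $Z_{F,F}$. This measure is $\mathbb L$-invariant, and the same expansion shows that it is $\theta$-positive. Since $h\to0$, its subsequential limits belong to $\mc G_\theta$. We divide by $hn^d$ and let $n\to\infty$, and find that $2\mu\langle F,\theta F'\rangle$ is at most the sum of the two suprema. To finish, replace $(F,F')$ by $(aF,F'/a)$ and optimize in $a$.
\end{proof}

Now fix $i\in\{1,2\}$, and put $u=x_3-x_i$ and $v=e_3-e_i$. Let $\theta_s$ be the reflection in $\{u=s\}$. For a continuous local function $F\ge0$ supported in a slab $\{s\le u\le s+M\}$, define
\[
F^{[p]}=\prod_{q=0}^{p-1}\sh_{qMv}(F\,\theta_sF),\qquad\mathfrak z(F)=\limsup_{p\to\infty}\omega(F^{[p]})^{1/2p}.
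\]

\begin{lemma}[Multiple reflections]\label{lem:multi}
If $F_1,\dots,F_k$ are such functions, and their slabs have disjoint interiors, then $\omega(\prod_jF_j)\le\prod_j\mathfrak z(F_j)$.
\end{lemma}

\begin{proof}
For a continuous local $H\ge0$ supported in $\{u\ge s\}$, put $\|H\|_s^2=\omega(H\,\theta_sH)$. Lemma \ref{lem:fold} gives $\omega(H)\le\|H\|_s$. We may fill the gaps between the slabs with the function $1$. It then suffices to prove that
\[
\|FH\|_s\le\mathfrak z(F)\|H\|_{s+M}
\]
when $F$ is supported in $\{s\le u\le s+M\}$ and $H$ is supported in $\{u\ge s+M\}$.

Let $b_p$ be the value of $\omega$ on the product of $2p$ consecutive mirror images of $F$, capped by $H$ at one end and by its mirror image at the other. Then $b_0=\|H\|_{s+M}^2$ and $b_1=\|FH\|_s^2$. Folding at the boundary of the cap gives $b_p^2\le b_0b_{2p}$. Hence $b_1\le b_0^{1-1/p}b_p^{1/p}$ when $p$ is a power of two. Since $b_p\le\|H\|_\infty^2\,\omega(F^{[p]})$, the claim follows as $p\to\infty$.
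\end{proof}

\subsection{Approximate translation invariance}

Proposition \ref{prop:gd} controls translations across the slice. Diagonal mirrors turn these into translations within the slice. It will be important that all scales are controlled at the same time.

\begin{prop}\label{prop:hom}
Fix an integer $r\ge1$, a direction $i\in\{1,2,3\}$, a point $y\in\Sigma$ and a finite set $J$ of nonnegative integers. For $k\in J$, let $\Phi_k$ be a real gauge-invariant function of $Y$ on the edges of $\Sigma$ within distance $r2^k$ of $y$. Suppose that $\Phi_k$ is $r2^{-k/2}$-Lipschitz, and let $t_k$ be an integer with $|t_k|\le r2^k$. Then, for some $c_r>0$ depending only on $r$ and $N$,
\[
\omega\Big(\exp\Big[c_r\beta\sum_{k\in J}(\Phi_k-\sh_{t_ke_i}\Phi_k)^2\Big]\Big)\le2^{|J|}.
\]
\end{prop}

\begin{proof}
We may take $y=0$. Call a family $(F_k)$ \emph{dominated} if $\omega(\exp\sum h_kF_k)\le\exp(C_r\sum h_k^2/\beta)$ for all real $h_k$. By Cauchy--Schwarz, a sum of boundedly many dominated families is dominated. It suffices to show that $(\Phi_k-\sh_{t_ke_i}\Phi_k)$ is dominated, since we can then average over independent Gaussian $h_k$ of variance $\beta/(4C_r)$.

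Put $f_k=\nz\Phi_k$. The function $\sum h_k\Phi_k$ is $C_r(\sum h_k^2)^{1/2}$-Lipschitz. So $(\Phi_k-f_k)$ is dominated by Gaussian concentration, and the same holds for the translates. We may therefore work with $f_k$.

\emph{The case $i=3$.} Write each increment as a telescoping sum and apply Proposition \ref{prop:gd}. Only scales with $r2^k\ge|s|$ contribute to step $s$. Therefore
\[
\sum_sL_s^2\le C_r\sum_{k,l}|h_k||h_l|\,2^{-(k+l)/2}2^{\min(k,l)}\le C_r\sum_kh_k^2 .
\]

\emph{The case $i\in\{1,2\}$.} Put $\rho_k=r2^k$. We first record a consequence of the previous case. Since $\theta_s=\theta_0\sh_{-sv}$, that case, applied with a larger $r$, shows that
\begin{equation}\label{eq:mirrored}
\big(\theta_{s_k}(f_k-\sh_{t_k'e_3}f_k)\big)_k\ \text{ is dominated whenever }|s_k|,|t_k'|\le20\rho_k .
\end{equation}

Next let $g_k$ be a translate of $f_k$ along $e_i$ by at most $\rho_k$, and let $s_k$ be an integer in $[9\rho_k,11\rho_k]$. We claim that $(g_k-\theta_{s_k}g_k)$ is dominated. Put $g_k^\pm=\sh_{(s_k\pm2\rho_k)e_3}g_k$. These two functions are supported on opposite sides of $\{u=s_k\}$. The function
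\[
F_k=\exp\big(h_k(g_k^+-\theta_{s_k}g_k^-)\big)
\]
is supported in the slab $\{s_k\le u\le s_k+5\rho_k\}$, and these slabs are disjoint. Moreover,
\[
F_k\,\theta_{s_k}F_k=e^{h_k(g_k^+-g_k^-)}\cdot\theta_{s_k}e^{h_k(g_k^+-g_k^-)}.
\]
Thus $F_k^{[p]}$ is a product of two factors. One is the exponential of a sum of $p$ increments in direction $e_3$, with disjoint supports, and the other is a mirror image of such an exponential. Cauchy--Schwarz and Proposition \ref{prop:gd} give $\mathfrak z(F_k)\le\exp(C_rh_k^2/\beta)$. By Lemma \ref{lem:multi}, the family $(g_k^+-\theta_{s_k}g_k^-)$ is dominated. The claim now follows from the case $i=3$ and \eqref{eq:mirrored}, both applied to $g_k$.

Use the claim for $f_k$ with $s_k=10\rho_k$, and for $\sh_{t_ke_i}f_k$ with $s_k-t_k$ in place of $s_k$. Since $\theta_{s-t}\sh_{te_i}=\theta_s\sh_{te_3}$, the two mirror images differ by a family of the form \eqref{eq:mirrored}. Hence $(f_k-\sh_{t_ke_i}f_k)$ is dominated.
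\end{proof}

\section{Block fields}\label{sec:block}

\subsection{Definition}

We view a configuration on $\Sigma$ as a configuration on $\Z^3$, with directions $0,1,2$, which is $\tau$-periodic in $x_0$ if $\tau<\infty$. We only consider levels $k$ with $2^k\le\tau$. A box of radius $O(2^k)$ then covers each edge of $\Sigma$ boundedly many times.

Let $\Pol(A)$ be the partial isometry in the polar decomposition of $A$. We use three elementary facts.
\begin{itemize}
\item On the set of matrices within distance $1/2$ of $\UN$, the map $\Pol$ is unitary-valued, smooth and Lipschitz.
\item If $A$ is an average of unitaries within a small distance $a$ of each other, then $|\Pol(A)-A|\le Ca^2$.
\item If all plaquettes of a unitary connection on a box of bounded size are within $a$ of $I$, then in axial gauge all its edges are within $Ca$ of $I$.
\end{itemize}

Let $\kappa\in\{-1,0,1\}^3$ have independent coordinates, with probabilities $\frac14,\frac12,\frac14$. For $x\in2\Z^3$, let $\Gamma_x$ be a uniformly chosen shortest path from $x$ to $x+\kappa$. Given a \emph{coarse edge} $b=(x,x+2e_i)$, let $\gamma_b$ be the random path which follows $\Gamma_x$, takes two steps in direction $e_i$, and returns to $x+2e_i$ along the reversed translate of $\Gamma_x$. The \emph{block} of a connection $V$ is the connection $V'$ on $2\Z^3$ given by
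\[
V_b'=\Pol\big(\E\,V_{\gamma_b}\big).
\]

Put $U^0=\Pol(Y)$. For every $x\in\Z^3$, define $U^{j+1}$ on the lattice $x+2^{j+1}\Z^3$ by blocking $U^j$ on $x+2^j\Z^3$. Thus every axis-parallel segment of length $2^j$ carries a link of $U^j$, which depends on $Y$ only within distance $2^j-1$ of the segment. The construction commutes with gauge transformations, lattice symmetries and direct sums.

\begin{definition}
Let $a_j(x)$ be the maximum of $|U^j_p-I|$ over the plaquettes of $x+2^j\{-m,\dots,m\}^3$. A \emph{chain of height $k$} is a sequence $y_0,\dots,y_k\in\Z^3$ with $y_j-y_{j+1}\in2^j\{-1,0,1\}^3$. Its \emph{top} is $y_k$. The \emph{good set} $S_k$ consists of those $Y$ such that:
\begin{enumerate}
\item $Y_e$ is within $1/2$ of $\UN$ for each edge within distance $3m2^k$ of the origin;
\item $\sum_{j<k}a_j(y_j)^2\le\eps^2$ for each chain of height $k-1$ with top within distance $2m2^k$ of the origin.
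\end{enumerate}
\end{definition}

The set $S_k$ depends only on the edges in condition 1. Put
\[
D_k=2^k\{-m,\dots,m\}^3,\qquad D_j=D_{j+1}+2^j\{-1,0,1\}^3\quad(j<k).
\]
By induction on $j$, if $Y\in S_k$ and $j\le k$, then $U^j$ is unitary on $D_j$ and its plaquettes there are within $C\eps$ of $I$.

\subsection{The Lipschitz estimate}\label{sec:lip}

\begin{prop}\label{prop:lip}
Let $Y,\tilde Y\in S_k$, and let $\Delta$ be their distance on the edges which determine $S_k$. There are unitaries $g_x$, $x\in D_k$, periodic if $\tau<\infty$, such that for each edge $e=(x,x')$ of $D_k$,
\[
|U^k_e-g_x\tilde U^k_eg_{x'}^*|\le C2^{-k/2}\Delta,\qquad|U^k_e-\tilde U^k_e|\le C\Delta .
\]
\end{prop}

The point is that $C$ does not depend on $k$. A direct estimate loses a factor $1+Ca_j$ at level $j$, whereas we only control $\sum a_j^2$. We begin by showing that the first-order loss cancels.

Let $V$ be a $\mathrm U(2N)$-valued connection on $\Z^3$ with small plaquettes. We describe a variation by $\dot V_e=B_eV_e$, with $B_e$ anti-Hermitian, on positively oriented edges. For an anti-Hermitian function $\lambda$ on vertices, put $(d_V\lambda)_{(x,x')}=V_{(x,x')}\lambda_{x'}V_{(x,x')}^*-\lambda_x$. This is the variation produced by an infinitesimal gauge transformation. Define
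\[
(\mc C_VB)_x=\E\big[\dot V_{\Gamma_x}V_{\Gamma_x}^*\big],\qquad\mc T_VB=\dot V'\,V'^*+d_{V'}\mc C_VB .
\]
The operator $\mc T_V$ is linear and local, and it depends smoothly on $V$. By gauge covariance of blocking,
\begin{equation}\label{eq:ward}
\mc T_Vd_V\lambda=d_{V'}\lambda',\qquad\text{where }\lambda'_x=\E\big[V_{\Gamma_x}\lambda_{x+\kappa}V_{\Gamma_x}^*\big].
\end{equation}
At $V=I$ the contributions of the paths $\Gamma$ cancel, and
\[
(\mc T_IB)_b=2\sum_eP_b(e)B_e .
\]
Here $P_b$ is the law of a uniformly chosen one of the two middle edges of $\gamma_b$. It has weights $(1,2,1)/4$ in each transverse direction and $(1,3,3,1)/8$ in the direction of $b$. Three properties can be read off from these weights.
\begin{enumerate}
\item[(P1)] For fixed $e$, the numbers $8P_b(e)$ form a probability distribution on coarse edges. Under it, the mean of the midpoint of $b$ is the midpoint of $e$.
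\item[(P2)] Call two edges \emph{adjacent} if they differ by a translation by one lattice step. Any two adjacent edges lie in the support of some $P_b$.
\item[(P3)] Put $(\mc Iw)_e=8\sum_bP_b(e)w_b$. Each difference of $\mc Iw$ between adjacent edges is at most half of the largest nearby difference of $w$ between adjacent coarse edges.
\end{enumerate}

\begin{lemma}[Cancellation]\label{lem:step}
There is a constant $C_1$ with the following property. Suppose that $\sup_e|V_e-I|$ is small enough, that $1\le w_b\le2$, and that $B$ is finitely supported. Then
\[
2\sum_bw_b|(\mc T_VB)_b|^2\le\sum_e\big[(\mc Iw)_e+C_1(\alpha_e^2+o_e^2)\big]|B_e|^2 .
\]
Here $\alpha_e$ is the largest value of $|V-I|$, and $o_e$ is the largest difference of $w$ between adjacent coarse edges, both within distance $20$ of $e$.
\end{lemma}

\begin{proof}
Let $R_A$ be the derivative of $\mc T_{\exp(tA)}$ at $t=0$. Call $B^\circ$ \emph{constant} if it has a single value $X_i$ on all edges in direction $i$, for each $i$. We claim that for finitely supported $A$, constant $B^\circ$ and each $i$,
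\begin{equation}\label{eq:cancel}
\sum_{b\parallel e_i}\big\langle X_i,(R_AB^\circ)_b\big\rangle=0 .
\end{equation}
Take $\lambda_x=\sum_lx_lX_l$, so that $d_I\lambda=B^\circ$. Differentiating \eqref{eq:ward} along $V=\exp(tA)$ gives
\[
(R_AB^\circ)_b=\big[(\mc T_IA-d_I\mc C_IA)_b,\lambda_{b_+}\big]-2\sum_eP_b(e)[A_e,\lambda_{e_+}]+(d_I\dot\lambda')_b ,
\]
where the subscript $+$ denotes the terminal vertex. Sum over $b\parallel e_i$, and discard commutators with $X_i$, since these are orthogonal to $X_i$. The last term telescopes to zero. After summation by parts, the term with $d_I\mc C_IA$ is a commutator with $X_i$. In the other terms we may replace terminal vertices by midpoints. What remains is
\[
2\sum_{e\parallel e_i}\Big[A_e,\sum_bP_b(e)\big(\lambda_{\mathrm{mid}(b)}-\lambda_{\mathrm{mid}(e)}\big)\Big],
\]
which vanishes by (P1). This proves \eqref{eq:cancel}.

Now put $A=\log V$ and expand the left side of the lemma in powers of $A$. Let $\|\nabla B\|^2$ be the sum of squared differences of $B$ over adjacent edges. By (P2), the term of order zero is
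\[
8\sum_bw_b\big(\E_{P_b}|B|^2-\operatorname{Var}_{P_b}B\big)\le\sum_e(\mc Iw)_e|B_e|^2-c\|\nabla B\|^2 .
\]
The remainder after the first-order term is at most $C\sum_e\alpha_e^2|B_e|^2$.

The first-order term is $4\sum_bw_b\langle(\mc T_IB)_b,(R_AB)_b\rangle$. By linearity, it is a sum of contributions from the individual matrices $A_{e'}$. The contribution of $e'$ involves only $B$ and $w$ near $e'$. By \eqref{eq:cancel}, it vanishes if $B$ is constant there and $w$ is constant there in each direction. It is therefore at most
\[
C|A_{e'}|\,|B|\,\big(|\nabla B|+|\nabla w|\,|B|\big),
\]
where the norms are maxima near $e'$. By Young's inequality, the sum over $e'$ is at most $c\|\nabla B\|^2+C\sum_e(\alpha_e^2+o_e^2)|B_e|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lip}]
\emph{Step 1: passing to a direct sum.} Put $V^j=U^j\oplus\tilde U^j$ on $D_j$. Define matrices $h^j_x$ by $h^0_x=I$ and
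\[
h^{j+1}_x=\E\big[U^j_{\Gamma_x}h^j_{x+2^j\kappa}(\tilde U^j_{\Gamma_x})^*\big],
\]
where $\Gamma_x$ is scaled by $2^j$. These matrices are periodic if $\tau<\infty$. Put
\[
\lambda^j=\begin{pmatrix}0&h^j\\-(h^j)^*&0\end{pmatrix},\qquad B^j=d_{V^j}\lambda^j .
\]
Then $|B^j_e|=\sqrt2\,|U^j_eh^j_{x'}-h^j_x\tilde U^j_e|$ for $e=(x,x')$, so $\|B^0\|\le C\Delta$. By \eqref{eq:ward}, $B^{j+1}=\mc T_{V^j}B^j$ on $D_{j+1}$. In Steps 2 and 3 we show that
\begin{equation}\label{eq:Bdecay}
\|B^j\|_{D_j}\le C2^{-j/2}\Delta,\qquad j\le k .
\end{equation}
This statement is gauge-invariant.

For $R\le m-2$ and $x\in\Z^3$, define
\[
\eta_j^R(x)=(3/4)^{k-j}\eps+\sum_{l=j}^{k-1}(3/4)^{l-j}\max_p|V^l_p-I| ,
\]
where $p$ ranges over the plaquettes of $D_l$ within distance $R2^l$ of $x$. There is a chain with $y_l\in D_l$ for all $l$ which starts at the point of $D_0$ nearest to $x$. Applying the definition of $S_k$ to this chain and using Young's inequality, we get
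\begin{equation}\label{eq:envelope}
\sum_{j\le k}\eta_j^R(x)^2\le C\eps^2 .
\end{equation}
We will twice use the following observation. Suppose that $u_k\le C\eps$ and
\begin{equation}\label{eq:rec}
u_j(x)\le\tfrac23\max_{|x'-x|\le R2^j}u_{j+1}(x')+C\eta_j^R(x).
\end{equation}
Then iteration gives $u_j\le C\eta_j^{2R}$, because the displacement up to level $l$ is at most $R2^l$ and $\eta_l\le(4/3)^{l-j}\eta_j$. Every radius $R$ below is an absolute constant, and we take $m$ larger than all of them.

\emph{Step 2: choosing a gauge.} At level $k$ use axial gauge, so that $|V^k_e-I|\le C\eps$. Suppose that the gauge has been fixed on $D_{j+1}$. For $x\in D_j\setminus D_{j+1}$, let $\pi_x$ be the trilinear interpolation weights on $D_{j+1}$ of the point nearest to $x$ in the convex hull of $D_{j+1}$. Choose the gauge at $x$ so that $\sum_y\pi_x(y)V^j_{y\to x}$ is positive definite, where $y\to x$ is a fixed shortest path.

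Consider an edge $(x,x')$ of $D_j$ and a box of bounded size around it in $D_j$. On this box, let $a$ be the largest value of $|V^j_p-I|$, and let $\alpha'$ be the largest value of $|V^{j+1}_b-I|$. Using axial gauge, we can write $V^j_{(z,z')}=q_zq_{z'}^*+O(a)$ on the box, with $q_z$ unitary. Then $V^{j+1}_{(y,y')}=q_yq_{y'}^*+O(a)$, so $|q_y-q_{y'}|\le\alpha'+Ca$ for neighboring coarse vertices. The gauge condition gives
\[
q_x=\Pol\Big(\sum_y\pi_x(y)q_y\Big)+O(a)=\sum_y\pi_x(y)q_y+O(\alpha'^2+a).
\]
Trilinear interpolation halves differences. Hence
\[
|V^j_{(x,x')}-I|\le\tfrac12\alpha'+C\alpha'^2+Ca .
\]
As long as $\alpha'$ is small, this has the form \eqref{eq:rec}. By downward induction, if $\eps$ is small, then
\begin{equation}\label{eq:gauge}
|V^j_e-I|\le C\eta_j^R(x)\le C\eps
\end{equation}
for every edge $e$ of $D_j$ and either endpoint $x$ of $e$.

\emph{Step 3: weights.} In this gauge, set $V^j=I$ outside $D_j$ and $B^0=0$ outside $D_0$. Define $B^{j+1}=\mc T_{V^j}B^j$ on the whole lattice. By locality, this does not change $B^j$ on $D_j$. Define weights by $w^k=1$ and
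\[
w^j=\mc Iw^{j+1}+C_1(\alpha^2+o^2),
\]
where $\alpha$ and $o$ are computed from $V^j$ and $w^{j+1}$ as in Lemma \ref{lem:step}.

By (P3) and \eqref{eq:gauge}, the differences of $w^j$ between adjacent edges satisfy \eqref{eq:rec} as long as they are small. By downward induction they are therefore at most $C\eta_j^R$. Since $\mc I$ is a local average, \eqref{eq:envelope} now gives $1\le w^j\le1+C\eps^2\le2$. By Lemma \ref{lem:step}, the quantity $2^j\sum_ew^j_e|B^j_e|^2$ is nonincreasing in $j$. This proves \eqref{eq:Bdecay}.

\emph{Step 4: conclusion.} Each term in the average defining $h^{j+1}_x$ differs from $h^j_x$ by at most $\sum_{e\in\Gamma_x}|B^j_e|$. Summing \eqref{eq:Bdecay} over $j$ gives $|h^k_x-I|\le C\Delta$. Together with the bound on $B^k$, this proves the second estimate of the proposition.

Let $\rho^j_x$ be the distance from $h^j_x$ to $\UN$. For the same reason, $\rho^{j+1}_x$ is at most the minimum of $\rho^j$ over $x+2^j\{0,1\}^3$, plus $C$ times a local maximum of $|B^j|$. These sets of eight points are disjoint, so
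\[
\|\rho^{j+1}\|_{D_{j+1}}\le8^{-1/2}\|\rho^j\|_{D_j}+C2^{-j/2}\Delta .
\]
Since $\rho^0=0$, we get $\|\rho^k\|_{D_k}\le C2^{-k/2}\Delta$. Let $g_x$ be a unitary nearest to $h^k_x$, chosen periodically. The first estimate now follows from \eqref{eq:Bdecay}.
\end{proof}

\subsection{Crossing a hyperplane}

A block link which crosses a hyperplane depends on both sides, so reflection positivity does not apply to it directly. We show that it nearly factorizes.

Let $\theta$ be the reflection of $\Z^3$ in $\{x_i=0\}$, where $i\in\{0,1,2\}$. If $p_i>0$ and $2p_i$ is a multiple of $2^j$, let $\Pi^j(p)$ be the holonomy of $U^j$ along the straight path from $\theta p$ to $p$.

\begin{lemma}\label{lem:cross}
Let $k\ge1$ and $p_i\in\{2^k,\frac32\,2^k\}$. There is a random matrix-valued function $T$ of $Y$, chosen from a finite list independently of $Y$, with the following properties. It is always a contraction, and it depends only on edges in $\{0\le x_i\le p_i+2^k\}$. If $Y\in\sh_pS_k$, then $T$ and $\theta T$ are unitary and
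\[
\E_T\big|(\theta T)\,\Pi^k(p)-T\big|^2\le C\eps^2 .
\]
\end{lemma}

\begin{proof}
Assume $Y\in\sh_pS_k$. Let $\Gamma$ be the random path from $p$ to $p'=p+2^{k-1}\kappa$ at level $k-1$. Let $y_{k-1}$ be the projection of $p'$ onto the hyperplane. We claim that
\begin{equation}\label{eq:onecross}
\Pi^k(p)=\E\big[U^{k-1}_{\theta\Gamma}\,\Pi^{k-1}(p')\,(U^{k-1}_\Gamma)^*\big]+O\big(\E\,a_{k-1}(y_{k-1})^2\big).
\end{equation}
By covariance, we may work in a gauge in which all the relevant links are $e^{A}$ with $|A|\le C\min a_{k-1}(y_{k-1})$. It suffices to compare the terms linear in $A$. On the left, the connecting paths of consecutive links cancel. What remains is the expected integral of $A$ along the path which starts at $\theta p$, follows a translate of $\Gamma$, goes straight to $p'$, and returns to $p$ along $\Gamma$. Split this path at the hyperplane. The law of $\Gamma$ is reflection symmetric, so the first half has the same law as the first half of the path on the right side of \eqref{eq:onecross}. The second halves coincide. This proves \eqref{eq:onecross}.

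Let $p''$ be the point with the same projection as $p'$ and with $p''_i=2^{k-1}$. Let $T_{k-1}$ be the holonomy of $U^{k-1}$ from $p''$ straight to $p'$ and then backwards along $\Gamma$. The expression inside the expectation in \eqref{eq:onecross} equals $(\theta T_{k-1})^*\,\Pi^{k-1}(p'')\,T_{k-1}$.

Repeat this construction from $p''$ until level zero is reached. There the crossing path consists of two edges, and it factorizes exactly. The product of the one-sided pieces is a transport $T$ from a point of the hyperplane to $p$, and we define $T$ by the same product for all $Y$. Its links of level $j$ lie in $\{x_i\ge2^j\}$, apart from the one edge which touches the hyperplane. Hence $T$ has the stated support. The projections $y_0,\dots,y_{k-1}$ form a chain, so the errors add up to
\[
\big|\Pi^k(p)-\E_T[(\theta T)^*T]\big|\le C\eps^2 .
\]
Finally, if $\Pi$ is unitary and $X$ is a random unitary, then $\E|\Pi-X|^2=2\langle\Pi,\Pi-\E X\rangle$.
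\end{proof}

\section{Block fields stay small}\label{sec:small}

The following is the main estimate of the paper.

\begin{theorem}[Smallness on exponentially many scales]\label{thm:small}
If $2^n\le\tau$, then
\[
\omega(Y\notin S_n)\le C^{n+1}e^{-c\beta}.
\]
\end{theorem}

\begin{proof}
Call an event \emph{negligible} if it satisfies a bound of this form. A union of $C^{n+1}$ such events, with uniform constants, is negligible.

\emph{Step 1: reduction to one chain.} Let $\Phi$ be a Lipschitz function of $U^j$ on $2^j\{-m,\dots,m\}^3$ which is invariant under $\UN$-valued gauge transformations. By Proposition \ref{prop:lip}, it is a $C2^{-j/2}$-Lipschitz function of $Y\in S_j$. Its extension $\hat\Phi$ from $S_j$ satisfies the hypotheses of Proposition \ref{prop:hom}. We use the same notation for translates. In particular, we obtain functions $\hat a_j(x)$, whose definition commutes with coordinate reflections. For a chain $y$, put
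\[
\hat s(y)=\Big(\sum_j\hat a_j(y_j)^2\Big)^{1/2}.
\]

Let $\mc E_0$ be the event that $|\xi_e|\le\delta$ and $|Q_p-I|\le\delta$ for all edges and plaquettes of $\Sigma$ within distance $100m2^n$ of the origin. By \eqref{eq:plaq}, its complement is negligible. Everything below takes place in this region. On $\mc E_0$ we have the following implication.

\smallskip
\noindent$(*)$ \emph{If $\hat s\le\eps$ for every chain of height $k-1$ with top within $4m2^k$ of $z$, then $Y\in\sh_zS_k$.}
\smallskip

\noindent This follows by induction on $k$. Indeed, let $y$ be a chain which occurs in the definition of $\sh_zS_k$. A chain can be extended upwards by repeating its top. So the hypothesis for $(k,z)$ implies the hypothesis for each $(j,y_j)$, and hence $\hat a_j(y_j)=a_j(y_j)$.

Call a chain \emph{bad} if $\hat s>\eps/4$. Call a bad chain $y$ of height $k\ge1$ \emph{critical} if there is no bad chain of height $k-1$ with top within $8m2^k$ of $y_0$. On $\mc E_0$ no chain of height zero is bad. If $\mc E_0$ holds and $Y\notin S_n$, then $(*)$ provides a bad chain. Passing repeatedly to a nearby bad chain of lower height, we find a critical chain within distance $20m2^n$ of the origin. There are at most $C^{n+1}$ candidates. So we fix a chain $y$ of height $1\le k<n$, and bound the probability that $\mc E_0$ holds and $y$ is critical.

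On this event, $(*)$ gives $\hat a_j(y_j)=a_j(y_j)\le C\eps$ for all $j\le k$. For a unitary $U$ near $I$ we have $|U-I|\le|U-U^*|$. Since $a_0(y_0)\le C\delta$, there is a plaquette $P$ of $\{-m,\dots,m\}^3$ such that
\begin{equation}\label{eq:large}
\sum_{j=1}^k\big|U^j_{P_j}-(U^j_{P_j})^*\big|^2\ge4c_1\eps^2,\qquad P_j=y_j+2^jP,
\end{equation}
where $c_1>0$ depends only on $m$. We fix $P$ as well. It contains a direction $i\in\{1,2\}$. Shift coordinates so that $(y_0)_i=0$, and let $\theta$ be the reflection in $\{x_i=0\}$.

\emph{Step 2: the observables.} For $q\in\Z$, slide $P_j$ along $e_i$ until its center has coordinate $x_i=q2^j$. Let $H_{j,q}$ be the holonomy of $U^j$ around the resulting plaquette, starting in direction $e_i$ from the corner with the smallest coordinates. Let $p_j$ be this corner when $q=2$, so that $(p_j)_i=\frac32\,2^j$. Let $X_{j,q}$ be $H_{j,q}-H_{j,q}^*$, transported to $p_j$ by conjugating with the straight holonomy of $U^j$. For $q\ge2$, the matrix $X_{j,q}$ is one-sided. Reflection reverses the orientation of the plaquette, so when the links involved are unitary,
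\begin{equation}\label{eq:odd}
\theta X_{j,q}=-\Pi^j(p_j)\,X_{j,-q}\,\Pi^j(p_j)^* .
\end{equation}

Choose $M_0$ such that among any $M_0+1$ anti-Hermitian $N\times N$ matrices of norm at most $2$, some two are within distance $1/10$. Put $q_0=2M_0$, and assume $m\ge2q_0+4$. For $1\le j\le k$ and $2\le q\le q_0$, define
\[
\chi_j=|X_{j,2}|,\qquad\rho_{j,q}=|X_{j,2}-X_{j,2+2q}| .
\]
These are gauge-invariant. Let $d_j$ be the largest change in $\hat\chi_j$ or in any $\hat\rho_{j,q}$ under the following translations: those by $l2^je_i$ with $|l|\le m$, and the one which returns the plaquette with $q=2$ to $P_j$.

Let $\mc Y$ be the set of chains of height $k-1$ with top within $8m2^k$ of $y_0$. Let $\mc E$ be the event that $\mc E_0$ holds, that $\sum_jd_j^2\le\delta^2$, and that
\[
\sum_{j<k}\big(\hat a_j(y_j')-\hat a_j(y_j'\pm4m2^je_i)\big)^2\le\delta^2\qquad\text{for all }y'\in\mc Y\text{ and both signs.}
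\]
By Proposition \ref{prop:hom} and Markov's inequality, the complement of $\mc E$ is negligible.

\emph{Step 3: a one-sided event.} Let $A$ be the event that $\sum_j\chi_j^2\ge c_1\eps^2$ and
\[
\sum_{j<k}\hat a_j(y_j'+4m2^je_i)^2\le\eps^2/4\qquad\text{for all }y'\in\mc Y\text{ with }(y_0')_i\ge0 .
\]
This event is one-sided. If $\mc E$ holds, $y$ is critical and \eqref{eq:large} holds, then $A$ occurs, provided that $\delta$ is small. By Lemma \ref{lem:fold} with $F=\nz1_A$ and $F'=1$, together with \eqref{eq:noisyrp},
\[
\omega(A)^2\le\sup_{\nu\in\mc G_\theta}\nu(A\cap\theta A).
\]
It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\nu(A\cap\theta A)\le Cn\,\nu(\mc E^c)\qquad\text{for all }\nu\in\mc G_\theta .
\end{equation}

\emph{Step 4: reflection positivity.} Work on $\mc E\cap A\cap\theta A$. Every chain in $\mc Y$ then has $\hat s\le\eps/2+\delta\le\eps$. By $(*)$, we have $Y\in\sh_zS_j$ for all $j\le k$ and all $z$ within $4m2^j$ of $y_0$. So all hats in the definition of $d_j$ may be removed, and Lemma \ref{lem:cross} applies at each $p_j$. Let $T_j$ be the transport given by that lemma, and define the one-sided matrices
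\[
F_{j,q}=1\{\rho_{j,q}\le\chi_j/5\}\;T_jX_{j,q}T_j^* .
\]
When the indicator and its reflection both equal one, \eqref{eq:odd} and Lemma \ref{lem:cross} give
\begin{equation}\label{eq:anti}
\E_{T_j}\langle F_{j,q},\theta F_{j,q}\rangle=-\langle X_{j,q},X_{j,-q}\rangle+O(\eps)\,|X_{j,q}|\,|X_{j,-q}| .
\end{equation}
We claim that
\begin{equation}\label{eq:neg}
\sum_{q=2}^{q_0}\E_{T_j}\langle F_{j,q},\theta F_{j,q}\rangle\le-\tfrac12\chi_j^2+Cd_j^2 .
\end{equation}
If $d_j\ge\chi_j/100$, then every matrix involved has norm at most $101d_j$, and the claim is clear.

Suppose instead that $d_j<\chi_j/100$. Then all the relevant norms $|X_{j,q}|$ are within $\chi_j/100$ of $\chi_j$. If $\rho_{j,q}\le\chi_j/5$, then $|X_{j,q}-X_{j,-q}|\le0.21\chi_j$, because this quantity is a translate of $\rho_{j,q}$. It follows that $\langle X_{j,q},X_{j,-q}\rangle\ge0.9\chi_j^2$. By \eqref{eq:anti}, each term of \eqref{eq:neg} in which both indicators equal one is at most $-\chi_j^2/2$. The other terms vanish.

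It remains to find one $q$ for which both indicators equal one. Two of the matrices $X_{j,2+4l}$, $0\le l\le M_0$, are within $\chi_j/10$ of each other. Their indices differ by $2q$ for some $2\le q\le q_0$. For this $q$, both $\rho_{j,q}$ and $\theta\rho_{j,q}=|X_{j,-2}-X_{j,-2-2q}|$ are at most $0.12\chi_j$, while $\theta\chi_j\ge0.99\chi_j$. This proves \eqref{eq:neg}.

Let $\mc X=\sum_{j,q}\E_{T_j}\langle F_{j,q},\theta F_{j,q}\rangle$. For small $\delta$, \eqref{eq:neg} gives $\mc X\le-c_1\eps^2/4$ on $\mc E\cap A\cap\theta A$. All block links are contractions, so $|\mc X|\le Cn$ everywhere. Applying \eqref{eq:noisyrp} to the functions $1_AF_{j,q}$, we obtain
\[
0\le\nu\big(1_{A\cap\theta A}\,\mc X\big)\le-\frac{c_1\eps^2}4\,\nu(\mc E\cap A\cap\theta A)+Cn\,\nu(\mc E^c).
\]
This proves \eqref{eq:goal}, and with it the theorem.
\end{proof}

\section{Deconfinement and string tension}\label{sec:main}

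\subsection{Center symmetry breaking}

For $\zeta\in Z_G$, write $\zeta\cdot Q$ for the center transformation of $Q$. The following is the precise version of Theorem \ref{thm:inf1}.

\begin{theorem}\label{thm:deconf}
There is a constant $C$, depending only on $N$, with the following property. Let $\tau=2^n\ge8$ and $\beta\ge Cn$. Then there is a continuous, local, gauge-invariant, complex-valued function $f$ such that $f(\zeta\cdot Q)=\zeta f(Q)$ for all $\zeta\in Z_G$, and
\[
\re\mu\big(\bar f\,\sh_xf\big)\ge\tfrac12\qquad\text{for every torus state $\mu$ and every }x\in\{0\}\times\Z^3 .
\]
Consequently, there is a Gibbs state on $\Lambda_\tau$ whose images under the elements of $Z_G$ are all distinct.
\end{theorem}

\begin{proof}
Let $k=n-2$ and $p=2^ke_0$. Let $\Phi$ be the trace of the product of the four links of $U^k$ around the thermal circle through $p$. The unitaries in Proposition \ref{prop:lip} are periodic, so $\Phi$ is $C\tau^{-1/2}$-Lipschitz on $\sh_pS_k$. On the lift to $\Z^3$, a center transformation acts as a scalar gauge transformation. It therefore preserves $\sh_pS_k$ and multiplies $\Phi$ by $\zeta$.

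Let $\hat\Phi$ be a $C\tau^{-1/2}$-Lipschitz extension with $|\hat\Phi|\le N$ which is gauge-invariant and has the same transformation law. Put $f=\nz\hat\Phi$. Write $\|\cdot\|_2$ for the $L^2$ norm with respect to $\mu$ and the noise. The Gaussian Poincar\'e inequality gives $\|\hat\Phi-f\|_2\le C\beta^{-1/2}$.

\emph{The second moment.} Let $\theta$ be the reflection $x_0\mapsto-x_0$. On periodic configurations it agrees with the reflection in $\{x_0=\tau/2\}$. Apply Lemma \ref{lem:cross} at $p$ to each of these two hyperplanes. We obtain transports $T$ and $T'$, both supported in $\{0\le x_0\le\tau/2\}$. Put $F=TT'^*$ when this matrix is unitary, and $F=I$ otherwise. On $\sh_pS_k$ the lemma gives
\[
\E_{T,T'}\big|\Phi-\Tr\big(F(\theta F)^*\big)\big|^2\le C\eps^2 .
\]
Let $\operatorname{Ad}$ be the real adjoint representation of $\UN$ on $\mathfrak{su}(N)$. Then
\[
\big|\Tr\big(F(\theta F)^*\big)\big|^2=1+\langle\operatorname{Ad}F,\theta\operatorname{Ad}F\rangle ,
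\]
and by \eqref{eq:noisyrp} the right side has expectation at least $1$. Theorem \ref{thm:small} now gives $\|\hat\Phi\|_2\ge1-C\eps-Ce^{-c\beta}$. For small $\eps$ and large $\beta$, we conclude that $\mu(|f|^2)\ge3/4$.

\emph{Long-range order.} For a power of two $R\ge\tau$, let $\Phi_R$ be the average of $\sh_{z_1e_1+z_2e_2}\hat\Phi$ over $0\le z_1,z_2<R$. Each edge lies in the support of at most $C\tau^2$ of these terms. So the squared Lipschitz constant of $\Phi_R$ is at most $C\tau/R^2$. Apply Proposition \ref{prop:hom}, with the single scale $R$, to the real and imaginary parts of $\sqrt{R/\tau}\,\Phi_R$. This gives
\[
\|\Phi_R-\sh_x\Phi_R\|_2\le C\sqrt{\frac{\tau}{R\beta}}\qquad\text{for }x\in\{0\}\times\Z^3,\ |x|\le R .
\]
Since $\Phi_{2R}$ is an average of four such translates, $\|\Phi_{2R}-\Phi_R\|_2$ satisfies the same bound. Similarly, $\|\hat\Phi-\Phi_\tau\|_2\le C\beta^{-1/2}$. Summing over dyadic scales gives $\|\hat\Phi-\Phi_R\|_2\le C\beta^{-1/2}$ for all $R$. Given $x$, we take $R\ge|x|$ and obtain $\mu(|f-\sh_xf|^2)\le C/\beta$. Hence
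\[
\re\mu(\bar f\,\sh_xf)=\mu(|f|^2)-\tfrac12\mu(|f-\sh_xf|^2)\ge\tfrac12 .
\]

By the ergodic theorem, $\mu$ has $\Z^3$-ergodic components $\nu$ with $\nu(f)\ne0$, forming a set of positive measure. Almost every ergodic component of a translation-invariant Gibbs state is a Gibbs state \cite[Chapter 14]{Geo11}. The images of such a $\nu$ under $Z_G$ give distinct expectations to $f$.
\end{proof}

\subsection{The string tension}

Now let $\tau=\infty$, and regard $e_3$ as the time direction. Let $\mu$ be a torus state. Let $f$ be a continuous local function on $\Sigma$ which is covariant with endpoints $0$ and $Re_1$. Define
\[
C_f(t)=N^{-1}\mu\langle f,f^{(t)}\rangle .
\]
If $f$ is the holonomy of the straight path, then $C_f(t)$ is the expectation of the rectangular Wilson loop $W_{R\times t}$. The \emph{static potential} is the lowest energy that any such $f$ can reach:
\[
\mc V_\mu(R)=\inf_f\,\liminf_{t\to\infty}\frac{-\log C_f(2t)}{2t}.
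\]
Its string tension is $\sigma_\mu=\inf_{R\ge1}\mc V_\mu(R)/R$. The following is the precise version of Theorem \ref{thm:inf2}.

\begin{theorem}\label{thm:tension}
There are constants $C,c>0$, depending only on $N$, such that the following hold on $\Z^4$ for $\beta\ge C$.
\begin{enumerate}
\item For every torus state $\mu$ and every power of two $R\le e^{c\beta}$, we have $\mc V_\mu(R)\le C/\beta$. Moreover, $\sigma_\mu\le e^{-c\beta}$.
\item For all even integers $R,T\ge e^{c\beta}$,
\[
\sup_{\mu\in\mc G}\mu(W_{R\times T})\ge\exp\big(-e^{-c\beta}RT\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $c$ so small that the bound in Theorem \ref{thm:small} tends to zero as $\beta\to\infty$, uniformly over $2^n\le e^{c\beta}$.

\emph{Part 1.} Let $R=2^k\le e^{c\beta}$. By the second estimate of Proposition \ref{prop:lip}, the link of $U^k$ from $0$ to $Re_1$ is $C$-Lipschitz on $S_k$. Let $\Phi$ be a covariant $C$-Lipschitz extension with values in the contractions, and put $f=\nz\Phi$. On $S_k$ the matrix $\Phi$ is unitary. Theorem \ref{thm:small} and the Gaussian Poincar\'e inequality therefore give $C_f(0)\ge1/2$. By part 2 of Proposition \ref{prop:gd} and translation invariance,
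\[
C_f(0)-C_f(2)=\frac1{2N}\,\mu\big(|f-f^{(2)}|^2\big)\le\frac C\beta .
\]
Let $\theta$ be the reflection in $\Sigma$. We have $NC_f(s+t)=\mu\langle f^{(s)},\theta f^{(t)}\rangle$, so by reflection positivity the sequence $C_f(2t)$ is log-convex. Hence
\begin{equation}\label{eq:corr}
C_f(2t)\ge C_f(0)\big(C_f(2)/C_f(0)\big)^t\ge\tfrac12e^{-Ct/\beta}.
\end{equation}
This proves $\mc V_\mu(R)\le C/\beta$. Taking the largest admissible $R$ gives $\sigma_\mu\le2Ce^{-c\beta}/\beta\le e^{-c\beta}$ for large $\beta$.

\emph{Part 2.} Let $2a=2^k$ be the largest admissible $R$, and put $t=8ma$. We use coordinates $(x_1,x_3)$. After a translation, $C_f(2t)$ is the expectation of a loop observable $\mc W_0$. It consists of the straight segments $\{\pm a\}\times[-t,t]$, joined by copies of $f$ at heights $\pm t$. These copies are supported in $\{|x_1|\le7ma\}$. We remove them by two foldings.

The hyperplane $x_3=x_1$ meets the loop only at $(-a,-a)$ and $(a,a)$. So $\mc W_0=N^{-1}\langle F,\theta F'\rangle$, where $\theta$ is now the reflection in this hyperplane, $F$ is the transport along the part in $\{x_3\ge x_1\}$, and $F'$ is a one-sided contraction. Lemma \ref{lem:fold} gives
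\[
\omega(\mc W_0)^2\le\omega(\mc W_1),\qquad\mc W_1=N^{-1}\langle F,\theta F\rangle .
\]
The part of the new loop in $\{x_1+x_3\le0\}$ is the path from $(-a,a)$ through $(-a,-a)$ to $(a,-a)$. The rest of the loop, including both copies of $f$, lies on the other side. This path and its mirror image in $x_1+x_3=0$ form a square of side $2a$. A second application of Lemma \ref{lem:fold}, together with \eqref{eq:corr}, gives
\[
\omega(W_{2a\times2a})\ge\omega(\mc W_0)^4\ge\tfrac1{16}e^{-Ca/\beta}\ge e^{-C'a/\beta},
\]
where the last step uses $a\ge\beta$.

Finally, put $b(u,v)=\omega(W_{2u\times2v})$, so that $b(0,v)=b(u,0)=1$. Folding in a coordinate hyperplane one step away from the center of the rectangle gives $b(u,v)^2\le b(u-1,v)\,b(u+1,v)$, and likewise in the second variable. Here $b\ge0$, because torus states are reflection positive. Hence for $u,v\ge a$,
\[
b(u,v)\ge b(a,a)^{uv/a^2}\ge\exp\Big(-\frac{C'uv}{\beta a}\Big).
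\]
Since $a\ge e^{c\beta}/4$, part 2 follows for large $\beta$.
\end{proof}

\section{Open problems}\label{sec:open}

Matching bounds in the opposite direction would amount to a proof of confinement. The following questions seem closer to the methods of this paper.

\begin{enumerate}
\item Can one obtain the constant predicted by asymptotic freedom? We bounded the second-order term in Lemma \ref{lem:step} by its absolute value. It would be interesting to compute its typical size and compare it with the one-loop coefficient.
\item Can the constants be made uniform in $N$? Lemmas \ref{lem:strand} and \ref{lem:tilt} do not depend on the dimension, but the good sets and the pigeonhole argument of Section \ref{sec:small} do.
\item Does Theorem \ref{thm:deconf} hold for all $\tau$, and can the smeared loop be replaced by the straight Polyakov loop?
\item Does part 2 of Theorem \ref{thm:tension} hold in each torus state? By our proof, it would be enough to know that torus states are positive for diagonal mirrors.
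\item For $G=\mathrm{SU}(N)$, is the mass gap at most $e^{-c\beta}$? This would follow from Proposition \ref{prop:gd} and a lower bound, polynomial in $1/\beta$, on the variance of the noise-averaged block curvature at the largest scale. Such a bound needs a new idea, since all of our arguments apply equally to finite gauge groups.
\end{enumerate}

\end{document}
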